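# Global dynamics and quasi-invariant Gaussian measures for the periodic cubic NLS below white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu_s$ be the Gaussian measure on the circle with Cameron–Martin space $H^s$, so that $\mu_0$ is white noise. For $-10^{-3}\le s<1$ we construct a global flow $\mu_s$-almost everywhere for the Wick-ordered cubic Schrödinger equation, focusing or defocusing. We prove that $\mu_s$ is quasi-invariant uniformly in time, and that it is equivalent to an invariant probability measure. For $s<0$ the problem is supercritical for both the deterministic and the probabilistic scaling. The main tool is an elliptic equation, in the spectral parameter, for a nonlinear Strichartz norm of the solution.

## 1. Introduction

On $\mathbb T=\mathbb R/\mathbb Z$ consider
$$iu_t+u_{xx}=2\sigma\big(|u|^2-2M\big)u,\qquad M=\int_{\mathbb T}|u|^2,\quad \sigma=\pm1. \tag{1.1}$$
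On $L^2$, multiplication by $e^{-4i\sigma Mt}$ turns (1.1) into the usual cubic NLS. So (1.1) has a continuous global flow $\Phi_t$ on $L^2$, which preserves smoothness [B93].

Fix $\beta>0$ and put $w(n)=\beta(1+n^2)^s$ for $n\in2\pi\mathbb Z$. Let $\mu_s$ be the law of
$$u_0=\sum_n w(n)^{-1/2}g_ne^{inx},$$
where the $g_n$ are independent complex Gaussians with $\mathbb E|g_n|^2=1$. Almost surely, $u_0\in H^r$ exactly when $r<s-\frac12$. Up to equivalence of measures, changing the period or the coupling constant only changes $\beta$.

### Previous results

Oh and Tzvetkov [OT] proved that $\mu_s$, $s>\frac34$, is quasi-invariant for the fourth order NLS. Lower regularities were later reached for equations with stronger dispersion than (1.1) [OST, OS, FTo], including white noise for the fourth order equation [OTW]. In [OT, Remark 1.4] they asked what happens for the second order equation when $s$ is not an integer. The best results I know for (1.1) are the following.

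* **Quasi-invariance** holds for integers $s\ge1$ (Bourgain [B94], Zhidkov [Z]) and for $s>\frac56$ (Forlano–Trenberth [FT]).
* **For $s>0$** the flow exists, because (1.1) is globally well-posed in $\mathcal FL^q$ for $2\le q<\infty$ (Grünrock–Herr [GH], Oh–Wang [OW]).
* **For $s=0$** the problem is critical for the probabilistic scaling of Deng–Nahmod–Yue [DNY]. Invariance was conjectured in [OQV]. The recent preprint [W] announces a strong solution with white noise data. I have not been able to consult its full text, and I claim no novelty at $s=0$.
* **For $s<0$** I know of no construction of strong solutions, even locally in time. The nonlinear frequencies $|\hat u(n)|^2$ then grow like a power of $|n|$.

### The result

Let $J_\varepsilon$, $0<\varepsilon\le1$, be the Fourier multiplier $(w/w_\varepsilon)^{1/2}$. For $s\le0$ we take $w_\varepsilon(n)=w(n)+\varepsilon^2n^2$, and for $s>0$ the slight variant (5.1). Almost surely $J_\varepsilon u_0\in L^2$ and $J_\varepsilon u_0\to u_0$ in $H^{-1}$.

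**Theorem.** *Let $-10^{-3}\le s<1$, $\beta>0$ and $\sigma=\pm1$. Put $u_\varepsilon(t)=\Phi_t(J_\varepsilon u_0)$.*

1. *For every $t\in\mathbb R$ and $r<s-\frac12$, $u_\varepsilon(t)$ converges in probability in $H^r$ as $\varepsilon\to0$. The limit $u(t)=:\Phi_t(u_0)$ is continuous in probability in $t$. Convergence also holds in probability in $L^1_{\rm loc}(\mathbb R;H^{-1})$. In particular, the nonlinearities of the $u_\varepsilon$ converge as distributions to $iu_t+u_{xx}$.*
2. *For all $t,t'$ we have $\Phi_{t+t'}=\Phi_t\circ\Phi_{t'}$ $\mu_s$-almost everywhere. The Floquet discriminant of the Lax operator is conserved.*
3. *Each $(\Phi_t)_*\mu_s$ is equivalent to $\mu_s$. The densities are uniformly integrable over all $t\in\mathbb R$.*
4. *The flow has an invariant probability measure equivalent to $\mu_s$.*

*For $s>0$, $\Phi_t$ is the flow of [OW].*

The new cases are all four statements for $s<0$, and statements 3 and 4 for $0<s<1$, apart from quasi-invariance at fixed time for $s>\frac56$. With [FT], the theorem gives quasi-invariance for every $s\ge-10^{-3}$. This answers the question of [OT] in the whole range $s>\frac12$ where the unrenormalized equation is defined, since the gauge transformation preserves $\mu_s$ [OT, Lemma 4.4].

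The number $10^{-3}$ is not optimized. For $s<0$, I do not prove that sample paths are continuous in time, nor that every mollification converges. However, Proposition 4.4 shows that any other approximation has the same limit, provided the quantity $\Lambda$ of Section 3 stays tight at times $0$ and $t$.

### Method and quoted tools

Section 2 derives the elliptic equation from an interaction functional, in the spirit of [PV]. The maximum principle then gives a Strichartz estimate and controls the time evolution of the Floquet solutions. Stability follows by Liouville's theorem, as in the uniqueness proof for Baker–Akhiezer functions [Kr].

We build invariant measures by superposing conserved quantities as in [KVZ, KT], and regularize them by the Hamiltonian as in [OQV]. The Strichartz estimate is what makes their densities uniformly integrable.

Besides Gaussian hypercontractivity and concentration, we use three results.

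**(Q1)** [LRS, B94]. Let $\pi_\varepsilon$ be the law of $\sum(\beta+\varepsilon^2n^2)^{-1/2}g_ne^{inx}$. The Gibbs measure $e^{-\sigma\varepsilon^2\int|u|^4}d\pi_\varepsilon$ is finite on $L^2$ balls and invariant under the cubic NLS. It is also invariant under constant phase rotations, so conditioning on $M$ shows that it is invariant under (1.1).

**(Q2)** [KVZ, Theorem 1.3]. For $-\frac12<r<0$, $\sup_t\|\Phi_tu\|_{H^r}$ is bounded in terms of $\|u\|_{H^r}$.

**(Q3)** Lyons' extension and continuity theorems [L, FV], for absolutely continuous paths.

* Suppose the first two iterated integrals over each subinterval $J$ are bounded by $c(J)^{2/5}$ and $c(J)^{4/5}$, with $c$ continuous and superadditive. Then the $n$-th is bounded by $(Cc(J)^{2/5})^n$.
* Suppose that along a sequence of paths the first two iterated integrals converge uniformly, and are bounded by $C|J|^\theta$ and $C|J|^{2\theta}$ with $\theta>\frac13$. Then the solutions of a linear equation with drift driven by these paths converge uniformly. Their limit depends only on the limits of those two integrals.

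**Notation.** Throughout,
$$\alpha=\tfrac1{1000},\qquad a=\tfrac1{500},\qquad b=\tfrac1{400}.$$
The letters $\kappa,N,K$ denote powers of $2$ that are at least $1$. $P_N$ is the projection onto $|n|\le N$. Constants may depend on $s$ and $\beta$, but never on $\varepsilon$.

## 2. An identity for the Floquet solution

Write $\lambda=\xi+i\eta$ and $\partial=\frac12(\partial_\xi-i\partial_\eta)$. The operators $\nabla$ and $\Delta$ act in $(\xi,\eta)$. Equation (1.1) is the compatibility condition for $\psi_x=\mathcal A\psi$ and $\psi_t=\mathcal T\psi$, where
$$\mathcal A=\begin{pmatrix}i\lambda&u\\ \sigma\bar u&-i\lambda\end{pmatrix},\qquad
\mathcal T=\begin{pmatrix}-2i\lambda^2-i\sigma(|u|^2-2M)&iu_x-2\lambda u\\ -\sigma(i\bar u_x+2\lambda\bar u)&2i\lambda^2+i\sigma(|u|^2-2M)\end{pmatrix}.$$
Hence the Floquet discriminant, which is the trace of the monodromy of $\psi_x=\mathcal A\psi$, is conserved. So is the logarithm $\gamma(\lambda)\ge0$ of the spectral radius of the monodromy.

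We work in the component of $\{\eta>0,\ \gamma>0\}$ containing $i\eta$ for large $\eta$. There we have a solution $\psi$, unique up to a scalar and locally holomorphic in $\lambda$, with
$$\psi(x+1)=e^{ip}\psi(x),\qquad \operatorname{Im}p=\gamma.$$
The ratio $f=\psi_2/\psi_1$ is periodic in $x$ and meromorphic in $\lambda$, and
$$f_x=\sigma\bar u-2i\lambda f-uf^2. \tag{2.1}$$

Put $\mathfrak n=|\psi_1|^2-\sigma|\psi_2|^2$. Then $\mathfrak n_x=-2\eta(|\psi_1|^2+\sigma|\psi_2|^2)$. When $\sigma=1$, this strict monotonicity shows that $\gamma>0$, $\mathfrak n>0$ and $|f|<1$ on the whole upper half-plane. For either sign define $k=-\frac12\partial_x\log\mathfrak n$. Then
$$k-\eta=\frac{2\sigma\eta|f|^2}{1-\sigma|f|^2},\qquad \int_{\mathbb T}k\,dx=\gamma. \tag{2.2}$$
Moreover,
$$|k|\le\eta\ \text{ if }\sigma=-1,\qquad k\text{ is positive and nondecreasing in }\eta\ \text{ if }\sigma=1. \tag{2.3}$$
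For the second claim, note that $k/\eta$ is the hyperbolic cosine of the hyperbolic distance from $0$ to $f$. By the Schwarz–Pick lemma, this distance changes by at most $\log(\eta'/\eta)$ when $\eta$ increases to $\eta'$.

Fundamental matrices are continuous in $u$ for the weak topology on $L^2$ balls, locally uniformly in $(x,\lambda)$ [GK]. The same therefore holds for $k$ and its $\lambda$-derivatives, where $\eta,\gamma>0$.

Let $m$ be the periodic, mean-zero solution of $m_x=\gamma-k$, and let $h=\gamma-\eta$. For a solution of (1.1) and a time $t$, define
$$B=\int_{\mathbb T}m\,\partial k\,dx,\qquad S=\eta\int_0^t\!\!\int_{\mathbb T}k^2\,dx\,dt'-\frac t3(\eta^3+2\gamma^3).$$
Equivalently,
$$S=\eta\int_0^t\!\!\int_{\mathbb T}(k-\eta)^2\,dx\,dt'-t\big(2\eta h^2+\tfrac23h^3\big). \tag{2.4}$$
For a smooth solution, evolve $\psi$ by $\psi_t=\mathcal T\psi$ and put
$$j=\tfrac12\partial_t\log\mathfrak n,\qquad \langle j\rangle=\int_{\mathbb T}j\,dx,\qquad Z=\int_0^t\langle j\rangle\,dt'-4t\gamma\operatorname{Re}p.$$

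**Lemma 2.1.** *For smooth solutions,*
$$\gamma^2\,\partial(Z/\gamma)=B(t)-B(0)+2i\,\partial S. \tag{2.5}$$
*For all $L^2$ solutions,*
$$\mathcal LS:=\Delta S-\frac{2\nabla\gamma}{\gamma}\cdot\nabla S=-2\gamma^2\operatorname{Im}\bar\partial\Big(\frac{B(t)-B(0)}{\gamma^2}\Big). \tag{2.6}$$

*Proof.* Put $d=1-\sigma|f|^2$ and $c=k/\eta=2/d-1$, and write $uf/d=\chi_1+i\chi_2$ with $\chi_1,\chi_2$ real. The formula for $\mathcal T$ and (2.1) give
$$j=4\xi k+4\eta\chi_2,\qquad c_x=4\chi_1+2\eta(c^2-1).$$
Since $\partial\bar f=0$,
$$\partial\chi_1=\frac{(u+\sigma\bar u\bar f^{\,2})\,\partial f}{2d^2}=i\,(c\,\partial\chi_2-\chi_2\,\partial c).$$
Therefore
$$\begin{aligned}k\,\partial j-j\,\partial k&=2k^2-4i\eta^2\partial\chi_1\\&=2\eta^2c^2+2i\eta^2\partial\big(\eta(c^2-1)\big)-i\eta^2\partial c_x\\&=2i\,\partial\big(\eta k^2-\tfrac13\eta^3\big)-i\eta^2\partial c_x .\end{aligned}$$
The resulting identity extends to the poles of $f$ by continuity.

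Next, $k_t=-j_x$ and $m_t=j-\langle j\rangle$. Integrating by parts,
$$B_t=\int(j-\langle j\rangle)\,\partial k+\int(\gamma-k)\,\partial j=\gamma^2\partial\big(\langle j\rangle/\gamma\big)-2i\,\partial\Big(\eta\int k^2-\tfrac13\eta^3\Big).$$
Because $p$ is holomorphic, $\partial\operatorname{Re}p=i\,\partial\gamma$. Thus $4\gamma^2\partial\operatorname{Re}p=2i\,\partial(\frac23\gamma^3)$. Integration in time gives (2.5).

To get (2.6), divide by $\gamma^2$, apply $\bar\partial$, and take imaginary parts. It extends to $L^2$ solutions by approximation. ∎

## 3. Small fields

Let $z=z_\lambda(u)$ be the periodic solution of the linearized equation $z_x=\sigma\bar u-2i\lambda z$. For $\eta\ge\frac12$,
$$\|z_{i\eta}\|_2^2=\sum_n\frac{|\hat u(n)|^2}{4\eta^2+n^2},\qquad \|u\|_{H^{-1}}\le2\eta\|z_{i\eta}\|_2. \tag{3.1}$$
Let $z_3$ be the periodic solution of $\partial_xz_3=-2i\lambda z_3-uz^2$. At $\lambda=i\eta$ define
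$$e_\eta=\frac{\sigma(\gamma(i\eta)-\eta)}{2\eta},\qquad r_\eta=e_\eta-\|z_{i\eta}\|_2^2,\qquad r^{(4)}_\eta=-\frac\sigma{2\eta}\operatorname{Re}\int uz_3 .$$
The quantity $e_\eta$ is conserved.

For an interval $J$ put
$$X_J=\int_Ju,\qquad A_J=\operatorname{Im}\iint_{x<y,\ x,y\in J}\bar u(x)u(y),\qquad d_J=\max\big(|X_J|,|A_J|^{1/2}\big).$$
For consecutive intervals,
$$A_{J\cup J'}=A_J+A_{J'}+\operatorname{Im}(\bar X_JX_{J'}), \tag{3.2}$$
so $d_J$ is subadditive. Let $\mathcal I_N$ be the set of dyadic intervals of length $1/N$ in $[0,1]$. For $I\in\mathcal I_\kappa$ put
$$\omega_I(u)=\sum_{N\ge\kappa}\Big(\sum_{J\in\mathcal I_N,\ J\subset I}d_J^{5/2}\Big)^{2/5}.$$
Every interval is a union of non-overlapping dyadic intervals, with at most two of each length. By Minkowski's inequality, $(\sum d_J^{5/2})^{2/5}\le2\omega_I$ for every partition of $I$.

Given $\lambda$ with $\eta\ge1$, choose $\kappa\le\eta<2\kappa$ and $n_0\in2\pi\mathbb Z$ with $|2\xi-n_0|\le\pi$. Set
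$$W_q=\|\omega_I(e^{-in_0x}u)\|_{\ell^q(\mathcal I_\kappa)}.$$
When $\xi=0$ we write $W_q(\kappa)$.

**Lemma 3.1.** *There is $c_0>0$ such that $W_\infty\le c_0$ implies the following. We have $\gamma>0$ and $|f|\le\frac12$, and for $1\le q\le\infty$,*
$$\|f\|_q+\|z\|_q\lesssim\kappa^{-1/q}W_q,\qquad \|f-z\|_q\lesssim\kappa^{-1/q}W_{3q}^3. \tag{3.3}$$
*We may take $p=\lambda-i\int uf$, and then $|p-\lambda|\lesssim\kappa W_\infty^2$. The solution $\psi^-$ that decays at $-\infty$ has $f^-:=\psi_1^-/\psi_2^-=O(W_\infty)$. If $\lambda=i\eta$, then*
$$|r_\eta|\lesssim\kappa^{-1}W_4^4,\qquad |r_\eta-r^{(4)}_\eta|\lesssim W_\infty^6. \tag{3.4}$$

*Proof.* Let $x\in I=[x_0,x_1]\in\mathcal I_\kappa$. Removing the diagonal of $\mathcal A$ leaves an off-diagonal system with entries $u(y)e^{-2i\lambda(y-x)}$ and $\sigma\bar u(y)e^{2i\lambda(y-x)}$. These are $v=e^{-in_0y}u$ and $\bar v$, multiplied by functions of bounded size and variation on $I$.

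Write each multiplier as an endpoint value plus the integral of its derivative. In a double integral, use the left endpoint for the earlier variable and the right endpoint for the later one. This expresses the first two iterated integrals of the entries as superpositions, of bounded total mass, of those of $(v,\bar v)$ over subintervals.

By (Q3), the $n$-th term of the Dyson series is therefore $O((C\omega_I)^n)$. It is diagonal for even $n$ and off-diagonal for odd $n$. So every solution whose ratio satisfies $|f(x_1)|\le1$ obeys
$$f(x)=e^{2i\lambda(x_1-x)}f(x_1)-\sigma\int_x^{x_1}e^{2i\lambda(y-x)}\bar u(y)\,dy+O\big(\omega_I(\omega_I+|f(x_1)|)^2\big), \tag{3.5}$$
$$\psi_1(x)=e^{-i\lambda(x_1-x)}\psi_1(x_1)\big(1+O(\omega_I^2+\omega_I|f(x_1)|)\big). \tag{3.6}$$
The integral in (3.5) is $O(\omega_I)$. The function $z$ satisfies (3.5) with no error term.

At $x=x_0$ the exponential in (3.5) has modulus at most $e^{-2}$. Hence the Möbius map $f(x_1)\mapsto f(x_0)$ sends the unit disc into the disc of radius $\frac12$. The composition over one period has a unique fixed point in the disc. By (3.6), the corresponding Floquet solution decays at $+\infty$.

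For this solution $|f(x_0)|\le\frac12|f(x_1)|+C\omega_I$. Taking $\ell^q$ norms over the nodes, first for $f$ and $z$ and then for $f-z$, gives (3.3). The bound on $p$ follows from (3.6) and $\partial_x\log\psi_1=i\lambda+uf$. The argument for $f^-$ is symmetric.

By (2.2), $e_\eta=\int|f|^2/(1-\sigma|f|^2)$. So (3.3), with $q=4$ and $q=\frac43$, gives the first bound in (3.4).

For the second, replace $(u,\sigma\bar u)$ by $(\tau u,\tau\sigma\bar u)$, where $\tau$ is complex and $|\tau|\le2c_0/W_\infty$. The construction still applies, and $\int\tau uf_\tau$ is holomorphic, even in $\tau$, and $O(\kappa)$. Cauchy's estimates give
$$\int uf=\int uz+\int uz_3+O(\kappa W_\infty^6).$$
Finally, $e_\eta=-\frac\sigma{2\eta}\operatorname{Re}\int uf$ and $\|z\|_2^2=-\frac\sigma{2\eta}\operatorname{Re}\int uz$. ∎

**Definition.** For $u\in L^2$, let $\Lambda(u)$ be the least $\Lambda\ge1$ with the following properties.

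* **(Λ1)** For all $N$, $J\in\mathcal I_N$ and $n_0\in2\pi\mathbb Z$,
$$d_J(e^{-in_0x}u)\le\Lambda(|n_0|+N)^aN^{-1/2}.$$
* **(Λ2)** For all $N$ and all dyadic $J$ with $|J|\ge1/N$,
$$|X_J(u)-X_J(P_Nu)|\le\Lambda N^{a-1/2},\qquad |A_J(u)-A_J(P_Nu)|\le\Lambda^2|J|^{1/2}N^{2a-1/2}.$$
* **(Λ3)** For $\eta\ge\max(1,|\lambda|/20)$ and all $x$,
$$\eta\,\Big|\int_0^x\big(|z_\lambda|^2-\|z_\lambda\|_2^2\big)\Big|\le\Lambda^2|\lambda|^{-1/4}.$$

Write $[n]=|J|^{-1}+|n|$. Integrating in one variable shows that, for $|n'|\le|n|$,
$$\Big|\iint_{x<y,\ x,y\in J}e^{-inx+in'y}\Big|\lesssim\frac1{[n]}\Big(\frac1{[n-n']}+\frac1{[n']}\Big). \tag{3.7}$$
The symmetric bound holds for $|n|\le|n'|$.

By Cauchy–Schwarz and (3.7), the normalized linear and quadratic forms in (Λ1)–(Λ3) are uniformly bounded on $L^2$. So **$\Lambda$ is continuous on $L^2$ and bounded on balls**. From (Λ1), and from $d_J\le|J|^{1/2}\|u\|_{L^2(J)}$, we also get
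$$W_\infty\lesssim\Lambda|\lambda|^a\eta^{-1/2},\qquad W_2\lesssim\|u\|_2\,\eta^{-1/2}. \tag{3.8}$$

**Lemma 3.2.** *Suppose $\Lambda(u_l),\Lambda(\tilde u_l)\le L$ and $u_l-\tilde u_l\to0$ in $H^{-1}$. Along a subsequence, the fundamental matrices for $u_l$ and $\tilde u_l$ have a common limit, for every $\lambda$ and locally uniformly in $x$.*

*Proof.* By (Λ1), $d_J\lesssim L|J|^{1/2-a}$ for all intervals $J\subset[0,1]$. By Arzelà–Ascoli, both sequences $(X,A)$ converge uniformly along a subsequence.

For fixed $N$, the functions $P_Nu_l$ are bounded by (Λ1), and $P_N(u_l-\tilde u_l)\to0$. By (Λ2), the two limits agree on dyadic intervals, hence on all intervals. Apply (Q3). ∎

## 4. Deterministic estimates

In this section constants may depend on a number $L\ge1$. Choose a large $R=R(L)$ and put
$$\mathcal D=\{|\lambda|\ge R,\ \eta\ge|\lambda|^{1/4}\}.$$
Suppose $\Lambda(u)\le L$. By (3.8), Lemma 3.1 applies on the disc of radius $\eta/2$ about each point of $\mathcal D$. Cauchy's estimates, (2.2) and $\int m=0$ give, on $\mathcal D$ and for $l\le2$,
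$$|f|+|f^-|\lesssim|\lambda|^a\eta^{-1/2},\qquad|\nabla^l(k-\eta)|\lesssim|\lambda|^{2a}\eta^{-l},\qquad|\nabla^lB|\lesssim|\lambda|^{4a}\eta^{-1-l}. \tag{4.1}$$
The conserved function $h$ satisfies the same bounds as $k-\eta$.

**Proposition 4.1.** *Let $u$ be an $L^2$ solution with $\Lambda(u(0))\le L$. Then*
$$|S|\le(C_L|t|+C_*)\,|\lambda|^{7/8}\qquad\text{on }\mathcal D,$$
*where $C_*$ depends only on $L$ and $M$. If also $\Lambda(u(t))\le L$, then $C_*$ depends only on $L$.*

*Proof.* We first claim that $|\mathcal LS|\le C_*|\lambda|^{4a}\eta^{-2}$. If $\Lambda(u(t))\le L$, this follows from (2.6) and (4.1). In general $\Lambda(u(t))\le C(M)$, so the same argument works outside a compact part of $\mathcal D$. On that compact part $\gamma\ge\eta/2$, and weak compactness of $L^2$ balls bounds $k$ and its derivatives uniformly in $t$.

The barrier $Y=\eta^{1/8}|\lambda|^{3/4}$ satisfies
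$$\Delta Y-\frac2\eta Y_\eta=-\Big(\frac{23}{64\eta^2}+\frac3{4|\lambda|^2}\Big)Y.$$
Also $\nabla\gamma/\gamma=(0,1/\eta)+O(|\lambda|^{2a}\eta^{-2})$. For large $R$ it follows that $\mathcal LY\le-Y/(4\eta^2)$ on $\mathcal D$.

By (3.3) and the second bound in (3.8), $h^2\le\int(k-\eta)^2\lesssim M^2/\eta$ for large $\eta$. So $S$ is bounded on $\mathcal D$ by (2.4), and $S/Y\to0$ at infinity. Put
$$Q=\sup_{\mathcal D}|S|/Y,\qquad Q_\partial=\sup_{\partial\mathcal D}|S|/Y.$$
The maximum principle, applied to $\pm S-(Q_\partial+4C_*)Y$, gives
$$Q\le Q_\partial+4C_*.$$

On $\partial\mathcal D$ we have $\eta^3\le C_LY$. If $\sigma=-1$, then (2.3) gives $|S|\lesssim|t|\eta^3$, so $Q_\partial\le C_L|t|$.

If $\sigma=1$, compare $\lambda\in\partial\mathcal D$ with $\lambda'=\xi+2i\eta\in\mathcal D$. Monotonicity of $k$ gives
$$|S(\lambda)|\le\tfrac12|S(\lambda')|+C|t|\eta^3.$$
Since $Y(\lambda')\le2^{7/8}Y(\lambda)$, we get $Q_\partial\le2^{-1/8}Q+C_L|t|$. In both cases the result follows, because $Q$ is finite. ∎

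Divide (2.4) by $t$ and let $t\to\infty$. The constant $C_*$ drops out, leaving a Strichartz estimate that is independent of the mass.

**Corollary 4.2.** *If $\Lambda(u(0))\le L$ and $\kappa\ge R$, then*
$$\limsup_{t\to\infty}\frac1t\int_0^t\!\!\int_{\mathbb T}\big(k(x,t',i\kappa)-\kappa\big)^2dx\,dt'\le C_L\kappa^{4a}.$$

Now let
$$\Sigma_1=\{\eta\ge|\lambda|/20,\ |\lambda|\ge2R\},\qquad\Sigma_2=\{\eta\ge|\lambda|/10,\ |\lambda|\ge4R\}.$$
We use the branch of $p$ given by Lemma 3.1 at time $0$.

**Proposition 4.3.** *Let $u$ be a smooth solution with $\Lambda(u(0)),\Lambda(u(t))\le L$ and $|t|\le T$. For all $x$ and all $\lambda\in\Sigma_2$,*
$$\Gamma(\lambda):=e^{2ip^2t}\,\frac{\psi_1(x,t,\lambda)}{\psi_1(x,0,\lambda)}=1+O_{L,T}\big(|\lambda|^{-1/8}\big).$$

*Proof.* We first show that $\Gamma(i\eta)\to1$, with no claim of uniformity. For smooth $u$ and $\lambda=i\eta$ we have $W_\infty=O(1/\eta)$. Hence $f=\sigma\bar u/(2i\lambda)+O(\eta^{-2})$, uniformly between times $0$ and $t$. It follows that $p^2=\lambda^2-\sigma M+O(1/\eta)$ and
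$$\partial_t\log\psi_1=\mathcal T_{11}+\mathcal T_{12}f=-2i\lambda^2+2i\sigma M+O(1/\eta)=-2ip^2+O(1/\eta).$$
This proves the claim. It is the step that selects the Wick ordering in (1.1).

On $\Sigma_1$, the function $\Gamma$ is holomorphic and has no zeros. Since $j=\langle j\rangle+m_t$,
$$\log|\Gamma|=Z+m(x,t)-m(x,0)+O(|\lambda|^{2a-1}).$$
At both times, (3.3) gives $k-\eta=2\sigma\eta|z|^2+O(|\lambda|^{4a-1})$. So $|m|\lesssim|\lambda|^{-1/4}$ by (Λ3). In particular, $Z(i\eta)\to0$.

Apply the interior gradient estimate for (2.6) on discs of radius $\eta/4$. Together with Proposition 4.1, it gives $|\nabla S|\lesssim|\lambda|^{-1/8}$ on $\Sigma_1$. Then (2.5) and (4.1) give
$$|\nabla(Z/\gamma)|\lesssim|\lambda|^{-17/8}.$$
Integrating from $i\infty$ yields $|Z|\lesssim|\lambda|^{-1/8}$.

Thus the harmonic function $\log|\Gamma|$ is $O(|\lambda|^{-1/8})$ on $\Sigma_1$. Consequently $|\Gamma'/\Gamma|\lesssim|\lambda|^{-9/8}$ on $\Sigma_2$. Integrate from $i\infty$ once more. ∎

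**Proposition 4.4 (stability).** *Given $L,T,\delta>0$, there is $\delta'>0$ with the following property. Let $u,\tilde u$ be $L^2$ solutions and let $|t|,|\tilde t|\le T$. Suppose that $\Lambda\le L$ at each of $u(0),u(t),\tilde u(0),\tilde u(\tilde t)$. Then*
$$|t-\tilde t|+\|u(0)-\tilde u(0)\|_{H^{-1}}<\delta'\quad\Longrightarrow\quad\|u(t)-\tilde u(\tilde t)\|_{H^{-1}}<\delta.$$

*Proof.* Take sequences $u_l,\tilde u_l,t_l,\tilde t_l$ satisfying the hypotheses, with the left side tending to $0$. We must show that the right side tends to $0$. Since $\Lambda$ and the flow are continuous on $L^2$, we may assume the solutions are smooth, after increasing $L$ by $1$.

Fix $x$. Let $U_l(\lambda)$ be the propagator of $\psi_t=\mathcal T\psi$ at $x$ from time $0$ to $t_l$. It is entire of order at most $2$ and has determinant $1$. It also satisfies
$$U_l(\bar\lambda)=\mathcal C\,\overline{U_l(\lambda)}\,\mathcal C^{-1},\qquad \mathcal C=\begin{pmatrix}0&1\\ \sigma&0\end{pmatrix}.$$
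On $\Sigma_2$,
$$U_l=\Psi_l(t_l)\begin{pmatrix}b_l^+&0\\0&b_l^-\end{pmatrix}\Psi_l(0)^{-1},\qquad\Psi=\begin{pmatrix}1&f^-\\ f&1\end{pmatrix}=I+O(|\lambda|^{a-1/2}).$$
Proposition 4.3 and $\det U_l=1$ give $b_l^\pm=e^{\mp2ip_l^2t_l}(1+O(|\lambda|^{-1/8}))$.

Hence $\|U_l\|\le Ce^{C|\lambda|^2}$ on $\Sigma_2$ and its reflection, uniformly in $l$. The rest of the plane is the union of a disc and two narrow sectors, in which $\operatorname{Re}\lambda^2\ge\frac12|\lambda|^2$ and $\operatorname{Re}\lambda^4\ge\frac12|\lambda|^4$. Apply the maximum principle there to $e^{-2C\lambda^2-\tau\lambda^4}U_l$, and let $\tau\downarrow0$. This gives a uniform bound $\|U_l\|\le C'e^{C'|\lambda|^2}$ on $\mathbb C$. The same holds for $\tilde U_l$.

By Montel's theorem, every subsequence has a further subsequence along which the times and all these holomorphic functions converge. By Lemma 3.2, $\Psi_l(0)$ and $\tilde\Psi_l(0)$ have the same limit. So do $p_l$ and $\tilde p_l$, because $ip$ is the increment over one period of a continuous logarithm of $\psi_1$.

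Let $\Psi$ and $\tilde\Psi$ be the limits at the final times. The entire function $G=\lim U_l\tilde U_l^{-1}$ satisfies
$$G=\Psi\begin{pmatrix}b^+/\tilde b^+&0\\0&b^-/\tilde b^-\end{pmatrix}\tilde\Psi^{-1}=I+O(|\lambda|^{-1/8})\qquad\text{on }\Sigma_2 .$$
The maximum principle for $e^{-\tau\lambda^4}G$, applied as before, shows that $G$ is bounded on $\mathbb C$. By Liouville's theorem, $G=I$. Both $\Psi$ and $\tilde\Psi$ have ones on the diagonal, so $\Psi=\tilde\Psi$.

We conclude that $f_l(x,t_l,i\kappa)-\tilde f_l(x,\tilde t_l,i\kappa)\to0$ for every $x$ and every $\kappa>4R$. By dominated convergence this also holds in $L^2_x$. Finally, (3.1), (3.3) and (3.8) give
$$\limsup_l\|u_l(t_l)-\tilde u_l(\tilde t_l)\|_{H^{-1}}\lesssim\kappa^{3a-1/2}.$$
Let $\kappa\to\infty$. ∎

It remains to show that $\Lambda(u_\varepsilon(t))$ is tight.

## 5. Invariant measures and Gaussian estimates

Define a signed measure on $\eta>\frac12$ by
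$$d\nu=\beta\,\frac{\sin\pi s}\pi\,\tau^s\,d\tau,\qquad\tau=4\eta^2-1.$$
It is finite on bounded intervals, and $|\nu|([\kappa,2\kappa])\lesssim\kappa^{2+2s}$. Put $\eta_\varepsilon=\infty$ if $s\le0$, and $\eta_\varepsilon=\varepsilon^{-1/(1-s)}$ if $s>0$. Set
$$w_\varepsilon(n)=\beta+\varepsilon^2n^2+\int_{1/2}^{\eta_\varepsilon}\Big(\frac1{4\eta^2}-\frac1{4\eta^2+n^2}\Big)d\nu. \tag{5.1}$$
By the Stieltjes formula for powers, the integral up to $\infty$ equals $w(n)-\beta$. So (5.1) agrees with the earlier definition when $s\le0$. In all cases $w_\varepsilon\to w$ pointwise, $w_\varepsilon\gtrsim w$, and $w_\varepsilon\ge\varepsilon^2n^2$.

Let $\mu^\varepsilon$ be the law of $J_\varepsilon u_0$. In Sections 5 and 6, $\mathbb E$ denotes expectation under $\mu^\varepsilon$. Define
$$V_\varepsilon=\sigma\varepsilon^2\int|u|^4-\int_{1/2}^{\eta_\varepsilon}r_\eta\,d\nu .$$

**Lemma 5.1.** *The measure $e^{-V_\varepsilon}d\mu^\varepsilon$ is finite on $L^2$ balls and invariant under $\Phi_t$.*

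*Proof.* The integral in (5.1) is bounded in $n$. So $\mu^\varepsilon$ is equivalent to $\pi_\varepsilon$, and by (3.1) its density is a constant times
$$\exp\Big(-\int_{1/2}^{\eta_\varepsilon}\Big(\frac M{4\eta^2}-\|z_{i\eta}\|_2^2\Big)d\nu\Big).$$
Therefore $e^{-V_\varepsilon}d\mu^\varepsilon$ is a constant multiple of
$$\exp\Big(-\int_{1/2}^{\eta_\varepsilon}\Big(\frac M{4\eta^2}-e_\eta\Big)d\nu\Big)\;e^{-\sigma\varepsilon^2\int|u|^4}d\pi_\varepsilon.$$
The first factor is conserved. It is bounded on $L^2$ balls, since $|e_\eta|\lesssim M\eta^{-2}$ for large $\eta$ by (3.3) and (3.8). Apply (Q1). ∎

If $s>0$, fix $\theta$ with $\frac{1+s}2<\theta<\min(1,\frac12+s)$, close enough to the lower endpoint that $\delta_0:=4\theta-2-2s$ lies in $(0,\frac1{10})$. If $s\le0$, put $\delta_0=\frac1{10}$.

Let $\Lambda_\varepsilon(u)$ be the least $\Lambda\ge\Lambda(u)$ satisfying the following conditions, in which $C_0$ is a large fixed constant.

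* **(Λ4)** For all $N$,
$$\varepsilon^2\big|\,\|u\|_4^4-\mathbb E\|u\|_4^4\,\big|\le\Lambda^4\varepsilon^{1/4},\qquad\varepsilon\|u-P_Nu\|_4\le C_0N^{-1/2}+\Lambda N^{-2/3}.$$
* **(Λ5)** If $s<0$, then $\int_\kappa^{2\kappa}|r^{(4)}_\eta-\mathbb Er^{(4)}_\eta|\,d|\nu|\le\Lambda^4\kappa^{-1/4}$ for all $\kappa$. If $s>0$, then $|X_J|\le\Lambda|J|^\theta$ for all dyadic $J$.

**Lemma 5.2.** *Uniformly in $\varepsilon$, and for $\eta\ge1$,*
$$\mathbb Ee^{c\Lambda_\varepsilon^2}\le C,\qquad\varepsilon^2\,\mathbb E\|u\|_4^4\lesssim\varepsilon^{-4\alpha},\qquad|\mathbb Er_\eta^{(4)}|\lesssim\eta^{4\alpha-2}.$$

*Proof.* The variances $v_n=1/w_\varepsilon(n)$ are even in $n$, and $v_n\lesssim(1+|n|)^{2\alpha}$. It suffices to prove $\|\Lambda_\varepsilon\|_{L^q}\lesssim\sqrt q$ for large $q$.

For a Gaussian polynomial of degree $l$, hypercontractivity bounds the $L^q$ norm by $q^{l/2}$ times the $L^2$ norm. Each second moment estimate below beats the required bound by a power of the relevant scale. Suprema over the countable families can therefore be bounded by summing $q$-th powers.

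*Condition (Λ1).* Put $H=|n_0|+N$. Then $\mathbb E|X_J|^2\lesssim H^{2\alpha}/N$, and (3.7) gives $\operatorname{Var}A_J\lesssim H^{4\alpha}/N^2$. Since $v_n$ is even,
$$\mathbb EA_J=\frac12\sum_nv_n\big(\varphi(n-n_0)-\varphi(n+n_0)\big),\qquad\varphi(n)=\frac1{Nn}-\frac{\sin(n/N)}{n^2},\quad\varphi(0)=0.$$
For $|n|\le2H$ use $|\varphi(n)|\lesssim1/(N[n])$. For $|n|>2H$ the difference is $O(H/(Nn^2))$. Thus $|\mathbb EA_J|\lesssim H^{2\alpha}\log(2H)/N$. These bounds suffice because $a>\alpha$.

*Condition (Λ2).* Both differences have mean zero. Their variances are $O(N^{2\alpha-1})$ and, by (3.7), $O(|J|N^{4\alpha-1})$.

*Condition (Λ3).* In the sector, $|2\lambda-n|\gtrsim|\lambda|+|n|$. For $n'\ne0$, the $n'$-th Fourier coefficient of $\eta|z_\lambda|^2$ is a sum of orthogonal terms. Its second moment is at most a constant times
$$\eta^2\sum_n(|\lambda|+|n|)^{2\alpha-2}(|\lambda|+|n+n'|)^{2\alpha-2}\lesssim|\lambda|^{1+2\alpha}(|\lambda|+|n'|)^{2\alpha-2}.$$
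Each $\lambda$-derivative of the coefficient gains a factor $|\lambda|^{-1}$. Sobolev embedding thus controls its supremum over each dyadic piece of the sector. Summing with weights $1/|n'|$ gives $|\lambda|^{2\alpha-1/2}\log(2|\lambda|)$, which suffices.

*Condition (Λ4).* We have $\sup v_n\lesssim\varepsilon^{-2\alpha}$ and $\sum v_n\lesssim\varepsilon^{-1-2\alpha}$. This gives the bound on $\mathbb E\|u\|_4^4=2(\sum v_n)^2$. Wick's formula gives
$$\operatorname{Var}\|u\|_4^4\lesssim\sup v_n\Big(\sum v_n\Big)^3\lesssim\varepsilon^{-3-8\alpha}.$$
The variable $\varepsilon\|u-P_Nu\|_4$ has mean $O(N^{-1/2})$. Since $H^{1/4}\subset L^4$, it is an $O(N^{-3/4})$-Lipschitz function of $(g_n)$. Gaussian concentration gives the second condition.

*Condition (Λ5).* For $s>0$, we have $\mathbb E|X_J|^2\lesssim|J|^{2\theta'}$ for some $\theta'>\theta$.

For the assertions about $r^{(4)}_\eta$, note that up to a factor of modulus one,
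$$\int uz_3=\sum_{n_1+n_3=n_2+n_4}\frac{\hat u(n_1)\overline{\hat u(n_2)}\hat u(n_3)\overline{\hat u(n_4)}}{(2i\eta-n_2)(2i\eta-n_3)(2i\eta-n_4)}.$$
The terms with $\{n_1,n_3\}\ne\{n_2,n_4\}$ are centered and orthogonal up to permutations. Their sum has variance $O(\eta^{8\alpha-3})$. The remaining terms sum to
$$2T_1T_2-\sum_n\frac{|\hat u(n)|^4}{(2i\eta-n)^3},\qquad T_l=\sum_n\frac{|\hat u(n)|^2}{(2i\eta-n)^l}.$$
Here $T_l$ has mean $O(\eta^{2\alpha+1-l})$, where for $l=1$ we pair $n$ with $-n$. Its standard deviation is $O(\eta^{2\alpha+1/2-l})$. Hence $r^{(4)}_\eta$ has mean $O(\eta^{4\alpha-2})$ and standard deviation $O(\eta^{4\alpha-5/2})$. Minkowski's inequality completes the proof. ∎

## 6. Uniform absolute continuity

Let $\mathcal E=\mathcal E_{L,\varepsilon}$ be the set of $u\in L^2$ such that $M(u)<L\varepsilon^{-2}$ and, at some time $t$,
$$\Lambda(\Phi_tu)<L\qquad\text{and, if }s>0,\qquad\|\Phi_tu\|_{H^{\theta-1}}<L.$$
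This set is open and invariant. Also $\mu^\varepsilon(\mathcal E)\to1$ as $L\to\infty$, uniformly in $\varepsilon$. Constants in this section may depend on $L$.

On $\mathcal E$, (4.1) and (2.3) give
$$|e_\eta|\lesssim\eta^{2a-1}\qquad(\eta\ge\tfrac12). \tag{6.1}$$
If $s>0$, then (Q2) also gives $\|u\|_{H^{\theta-1}}\lesssim1$ on $\mathcal E$. Define
$$D(u)^4=1+\sum_{\kappa\ge R(L)}\kappa^{-4b}\int_{\mathbb T}\big(k(x,i\kappa)-\kappa\big)^2dx.$$

The variable $\Lambda_\varepsilon$ has Gaussian tails, while $V_\varepsilon$ is quartic to leading order. The next lemma shows that $V_\varepsilon$ is subquadratic once $D$ is controlled.

**Lemma 6.1.** *There are constants $c_\varepsilon$ such that, for $u\in\mathcal E$ and $\Lambda=\max(\Lambda_\varepsilon(u),D(u)^{20})$,*
$$|V_\varepsilon(u)-c_\varepsilon|\lesssim\Lambda^{2-\delta_0},\qquad\|u\|_{H^{-1}}\lesssim\Lambda^{3/16}.$$

*Proof.* **Step 1: from nonlinear to linear $L^4$ bounds.** Choose a dyadic $\kappa_0\sim C_1\Lambda^{4/15}$, with $C_1$ large. We claim that, for all $\kappa\ge\kappa_0$,
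$$\|z_{i\kappa}\|_4\le2\Lambda^{1/20}\kappa^{b-1/2},\qquad W_4(\kappa)\lesssim\Lambda^{3/50}\kappa^{b-1/4}. \tag{6.2}$$
The first bound holds for all sufficiently large $\kappa$, because $u\in L^2$. We use downward induction. Assume the first bound at every scale larger than $\kappa$; we prove both bounds at $\kappa$.

The equation for $z$ and Bernstein's inequality give
$$\|P_Nu\|_4\lesssim\Lambda^{1/20}N^{b+1/2}\qquad(N\ge\kappa). \tag{6.3}$$
Fix $N\ge\kappa$, and put $v=P_{N'}u$ with dyadic $N'\sim N\Lambda^4$, $N'\ge N$. For $K\ge\kappa$,
$$\|X_J(v)\|_{\ell^4(\mathcal I_K)}\lesssim\Lambda^{1/20}K^{b-1/4}. \tag{6.4}$$
For $P_Kv$ this follows from Hölder's inequality. The piece of $v$ at frequency $K'\ge K$ has a primitive $F$ with
$$\|F\|_4+\|F'\|_4/K'\lesssim\Lambda^{1/20}K'^{\,b-1/2}.$$
The $\ell^4$ norm of $F$ on the grid of mesh $1/K'$ is at most $CK'^{1/4}$ times this quantity. Summing in $K'$ gives (6.4).

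By (3.2),
$$\|A_J(v)\|_{\ell^2(\mathcal I_K)}\le\sqrt2\,\|A_J(v)\|_{\ell^2(\mathcal I_{2K})}+\|X_J(v)\|^2_{\ell^4(\mathcal I_{2K})}.$$
Iterate from $K=N$ to $K=N'$. At the last scale use $|A_J|\le(\int_J|v|)^2$ and (6.3). This yields
$$\|A_J(v)\|_{\ell^2(\mathcal I_N)}\lesssim\Lambda^{1/10}N'^{\,2b}N^{-1/2}.$$
By (Λ2) and the choice of $N'$, replacing $v$ by $u$ changes the $\ell^4(\mathcal I_N)$ norm of $X_J$ by $O(N'^{\,a}N^{-1/4})$. It changes the $\ell^2(\mathcal I_N)$ norm of $A_J$ by $O(N'^{\,2a}N^{-1/2})$. Hence
$$\|d_J(u)\|_{\ell^4(\mathcal I_N)}\lesssim\Lambda^{3/50}N^{b-1/4}.$$
By Hölder's inequality,
$$W_4(\kappa)\le\sum_{N\ge\kappa}(N/\kappa)^{3/20}\|d_J\|_{\ell^4(\mathcal I_N)}. \tag{6.5}$$
This proves the second bound in (6.2), with a constant independent of $C_1$.

For large $C_1$ it follows that $W_\infty\le W_4\le c_0$, so Lemma 3.1 applies. By (2.2) and the definition of $D$, we have $\|f\|_4\le D\kappa^{b-1/2}$. By (3.3),
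$$\|z-f\|_4\le C\Lambda^{9/50}\kappa^{3b-1}\le\Lambda^{1/20}\kappa^{b-1/2}.$$
The last inequality holds for large $C_1$, since $\frac4{15}(\frac12-2b)>\frac{13}{100}$. This closes the induction.

At $\kappa=\kappa_0$ we obtain
$$\|u\|_{H^{-1}}+\|P_{\kappa_0}u\|_4\lesssim\kappa_0\|z_{i\kappa_0}\|_4\lesssim\Lambda^{3/16}. \tag{6.6}$$

**Step 2: the Gibbs term.** We show that $\varepsilon^2\|u\|_4^4$ differs from its mean by $O(\Lambda^{1.9})$. If $1/\varepsilon\ge\Lambda^{16}$, this follows from (Λ4).

Otherwise the mean is $O(\Lambda)$. Take $N\sim\varepsilon^{-1}+\varepsilon^{-3/4}\Lambda^{5/6}$. By (6.3), (6.6) and (Λ4),
$$\varepsilon^2\|u\|_4^4\lesssim\Lambda^{3/4}+\Lambda^{1/5}\varepsilon^2N^{2.01}+\varepsilon^{-2}\big(N^{-2}+\Lambda^4N^{-8/3}\big)\lesssim\Lambda^{1.9}.$$
When $s=0$ we have $\nu=0$, and the proof is complete.

**Step 3: the integral term for $s<0$.** We subtract the constant $\int_1^\infty\mathbb Er_\eta^{(4)}d\nu$. It is finite because $|\mathbb Er^{(4)}_\eta|\lesssim(\mathbb EM)^2\eta^{-4}$. Let $\kappa_1\ge\kappa_0$ be dyadic with $\kappa_1\sim C_1\Lambda^{16}$.

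* For $\eta\le\kappa_0$, use $\|z_{i\eta}\|_2\le(\kappa_0/\eta)\|z_{i\kappa_0}\|_2$. By (6.1) and (6.6), $\int_{1/2}^{\kappa_0}|r_\eta|\,d|\nu|\lesssim\Lambda^{3/8}$.
* By (3.4) and (6.2), $\int_{\kappa_0}^{\kappa_1}|r_\eta|\,d|\nu|\lesssim\Lambda^{6/25}\kappa_1^{4b}\lesssim\Lambda$.
* By Lemma 5.2, $\int_1^{\kappa_1}|\mathbb Er^{(4)}_\eta|\,d|\nu|\lesssim\kappa_1^{4\alpha}\lesssim\Lambda$.
* By (3.4), (3.8) and (Λ5),
$$\int_{\kappa_1}^\infty|r_\eta-\mathbb Er_\eta^{(4)}|\,d|\nu|\lesssim\sum_{\kappa\ge\kappa_1}\big(\Lambda^4\kappa^{-1/4}+\Lambda^6\kappa^{6a-1}\big)\lesssim1.$$

**Step 4: the integral term for $s>0$.** Since $\|u\|_{H^{\theta-1}}\lesssim1$, the proof of (6.4) with exponent $2$ gives $\|X_J\|_{\ell^2(\mathcal I_N)}\lesssim N^{1/2-\theta}$. Iterating (3.2) gives $d_J^2\le\sum_{J'\subset J}|X_{J'}|^2$, where the sum is over dyadic intervals. With (Λ5), we get
$$\|d_J\|_{\ell^2(\mathcal I_N)}\lesssim N^{1/2-\theta},\qquad\|d_J\|_{\ell^\infty(\mathcal I_N)}\lesssim\Lambda N^{-\theta}.$$
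The first bound shows that $W_\infty(\kappa)\le c_0$ for $\kappa\ge C_L$. Together, the two bounds give
$$\|d_J\|^4_{\ell^4(\mathcal I_N)}\lesssim N^{1-4\theta}\min(N,\Lambda^2)\le\Lambda^{2-\delta_0}N^{-1-2s-\delta_0/2}.$$
Use (6.1) for $\eta\le C_L$, and (3.4) and (6.5) for larger $\eta$. Then
$$\int|r_\eta|\,d|\nu|\lesssim1+\sum_\kappa\kappa^{1+2s}W_4(\kappa)^4\lesssim\Lambda^{2-\delta_0}.\qquad∎$$

**Proposition 6.2.** *For every $\delta>0$ there is $\delta'>0$ such that, for all $\varepsilon$, all $t\in\mathbb R$ and all Borel sets $F$,*
$$\mu^\varepsilon(F)<\delta'\quad\Longrightarrow\quad\mu^\varepsilon(\Phi_t^{-1}F)\le\delta. \tag{6.7}$$
*Moreover, for each $T$, the variables $\int_{-T}^T\|u_\varepsilon(t)\|_{H^{-1}}^{21/20}dt$ are tight.*

*Proof.* Take $L$ so large that $\mu^\varepsilon(\mathcal E)\ge\frac12$. By Lemma 5.1,
$$d\rho=\mathcal Z^{-1}\mathbf 1_{\mathcal E}\,e^{-(V_\varepsilon-c_\varepsilon)}d\mu^\varepsilon$$
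is an invariant probability measure, for the appropriate $\mathcal Z$.

For fixed $\kappa\ge R$, the function $\int(k-\kappa)^2dx$ is bounded on $\mathcal E$. Invariance, Fatou's lemma and Corollary 4.2 show that its $\rho$-mean is at most $C_L\kappa^{4a}$. Since $b>a$,
$$\int D^4\,d\rho\le C_L. \tag{6.8}$$

We next bound $\mathcal Z$ from both sides. By (4.1) and (2.3), $D(u)$ is bounded in terms of $\Lambda(u)$. So Lemma 6.1 gives $|V_\varepsilon-c_\varepsilon|\le C(y)$ on $\mathcal E\cap\{\Lambda_\varepsilon\le y\}$. With Lemma 5.2, this implies $\mathcal Z\gtrsim1$.

By Lemmas 5.2 and 6.1, for every $y'$,
$$\int_{\mathcal E\cap\{D\le y'\}}e^{2|V_\varepsilon-c_\varepsilon|}\,d\mu^\varepsilon\le C(y').$$
By (6.8) we can choose $y'$, independent of $\varepsilon$, with $\rho(D\le y')\ge\frac12$. This implies $\mathcal Z\lesssim1$.

Consequently, for all $y,y'$ and $F$,
$$\mu^\varepsilon(F)\le\mu^\varepsilon(\mathcal E^c)+\mu^\varepsilon(\Lambda_\varepsilon>y)+C(y)\rho(F), \tag{6.9}$$
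$$\rho(F)\le C_L\,y'^{-4}+C(y')\mu^\varepsilon(F)^{1/2}. \tag{6.10}$$
Apply (6.9) to $\Phi_t^{-1}F$, then use invariance and (6.10). Choosing $L,y,y',\delta'$ in this order proves (6.7).

Finally, let $\Lambda=\max(\Lambda_\varepsilon,D^{20})$. Then
$$\rho(\Lambda>y)\le\rho(D^{20}>y)+C\int_{\Lambda_\varepsilon>y}e^{C\Lambda_\varepsilon^{2-\delta_0}}d\mu^\varepsilon\lesssim y^{-1/5}.$$
By Lemma 6.1, $\rho(\|u\|_{H^{-1}}>y)\lesssim y^{-16/15}$. Hence $\int\|u\|_{H^{-1}}^{21/20}d\rho\lesssim1$. Invariance, Chebyshev's inequality and (6.9) give the last assertion. ∎

## 7. Proof of the theorem

**Convergence.** By Lemma 5.2 and (6.7), $\Lambda(u_\varepsilon(t))$ is tight, uniformly in $\varepsilon$ and $t$. By (6.7), so is $\|u_\varepsilon(t)\|_{H^r}$ for each $r<s-\frac12$.

Since $J_\varepsilon u_0\to u_0$ in $H^{-1}$, Proposition 4.4 shows that $u_\varepsilon(t)$ is Cauchy in probability in $H^{-1}$. It also shows that these processes are equicontinuous in probability on bounded time intervals. Interpolation extends both statements to $H^r$.

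Choose a jointly measurable version of the limit $u(t)=\Phi_t(u_0)$. Then $u_\varepsilon\to u$ in measure, jointly in time and in the random parameter. The last assertion of Proposition 6.2, Fatou's lemma and Hölder's inequality upgrade this to convergence in probability in $L^1([-T,T];H^{-1})$. This proves statement 1.

If $s>0$, then $J_\varepsilon u_0\to u_0$ almost surely in $\mathcal FL^q$ for $q>\max(2,1/s)$. So the limit is the flow of [OW].

**Absolute continuity.** Let $\delta,\delta'$ be as in (6.7), and let $F\subset H^{-1}$ be compact with $\mu_s(F)<\delta'$. Choose a closed neighborhood $F'$ of $F$ with $\mu_s(F')<\delta'$. Then $\mu^\varepsilon(F')<\delta'$ for small $\varepsilon$, and
$$\mathbb P(u(t)\in F)\le\liminf_{\varepsilon\to0}\mathbb P(u_\varepsilon(t)\in F')\le\delta.$$
By inner regularity, for all Borel sets $F$,
$$\mu_s(F)<\delta'\quad\Longrightarrow\quad\sup_{t\in\mathbb R}\mu_s(\Phi_t^{-1}F)\le\delta. \tag{7.1}$$

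**Group law.** The law of $u(t')$ is absolutely continuous with respect to $\mu_s$. Therefore $\Phi_t(J_\varepsilon u(t'))\to\Phi_t(u(t'))$ in probability, and $\Lambda$ is tight along these solutions at times $0$ and $t$.

The data $J_\varepsilon u(t')$ and $u_\varepsilon(t')$ both converge to $u(t')$. By Proposition 4.4, their images under $\Phi_t$ have the same limit. Thus $\Phi_t(u(t'))=u(t+t')$ almost surely.

By Lemma 3.2, the discriminant of $J_\varepsilon u_0$ converges in probability at each $\lambda$. Its limit defines the discriminant of $u_0$. The same lemma, applied to $J_\varepsilon u(t')$ and $u_\varepsilon(t')$, shows that it is conserved. This proves statement 2.

**Equivalence.** Suppose $\mu_s(F)>\delta$. Up to a null set, $F=\Phi_{-t}^{-1}(\Phi_t^{-1}F)$. So (7.1) forces
$$\inf_{t\in\mathbb R}\mu_s(\Phi_t^{-1}F)\ge\delta'. \tag{7.2}$$
Together, (7.1) and (7.2) prove statement 3.

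**Invariant measure.** By the Dunford–Pettis theorem, the closed convex hull of the densities of $(\Phi_t)_*\mu_s$ is weakly compact in $L^1(\mu_s)$. The push-forward operators commute and preserve this hull. By the Markov–Kakutani theorem they have a common fixed point in it. This fixed point is the density of an invariant probability measure, which is equivalent to $\mu_s$ by (7.2). This proves statement 4. ∎

## References

[B93] J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I, *Geom. Funct. Anal.* 3 (1993).

[B94] J. Bourgain, Periodic nonlinear Schrödinger equation and invariant measures, *Comm. Math. Phys.* 166 (1994).

[DNY] Y. Deng, A. Nahmod, H. Yue, Random tensors, propagation of randomness, and nonlinear dispersive equations, *Invent. Math.* 228 (2022).

[FT] J. Forlano, W. Trenberth, On the transport of Gaussian measures under the one-dimensional fractional nonlinear Schrödinger equations, arXiv:1812.06877.

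[FTo] J. Forlano, L. Tolomeo, Quasi-invariance of Gaussian measures of negative regularity for fractional nonlinear Schrödinger equations, arXiv:2205.11453.

[FV] P. Friz, N. Victoir, *Multidimensional Stochastic Processes as Rough Paths*, Cambridge, 2010.

[GH] A. Grünrock, S. Herr, Low regularity local well-posedness of the derivative nonlinear Schrödinger equation with periodic initial data, *SIAM J. Math. Anal.* 39 (2008).

[GK] B. Grébert, T. Kappeler, *The Defocusing NLS Equation and Its Normal Form*, EMS, 2014.

[Kr] I. Krichever, Methods of algebraic geometry in the theory of non-linear equations, *Russian Math. Surveys* 32 (1977).

[KT] H. Koch, D. Tataru, Conserved energies for the cubic NLS in 1-d, arXiv:1607.02534.

[KVZ] R. Killip, M. Vişan, X. Zhang, Low regularity conservation laws for integrable PDE, arXiv:1708.05362.

[L] T. Lyons, Differential equations driven by rough signals, *Rev. Mat. Iberoamericana* 14 (1998).

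[LRS] J. Lebowitz, H. Rose, E. Speer, Statistical mechanics of the nonlinear Schrödinger equation, *J. Stat. Phys.* 50 (1988).

[OQV] T. Oh, J. Quastel, B. Valkó, Interpolation of Gibbs measures with white noise for Hamiltonian PDE, arXiv:1005.3957.

[OS] T. Oh, K. Seong, Quasi-invariant Gaussian measures for the cubic fourth order nonlinear Schrödinger equation in negative Sobolev spaces, *J. Funct. Anal.* 281 (2021).

[OST] T. Oh, P. Sosoe, N. Tzvetkov, An optimal regularity result on the quasi-invariant Gaussian measures for the cubic fourth order nonlinear Schrödinger equation, *J. Éc. polytech. Math.* 5 (2018).

[OT] T. Oh, N. Tzvetkov, Quasi-invariant Gaussian measures for the cubic fourth order nonlinear Schrödinger equation, arXiv:1508.00824.

[OTW] T. Oh, N. Tzvetkov, Y. Wang, Solving the 4NLS with white noise initial data, *Forum Math. Sigma* 8 (2020).

[OW] T. Oh, Y. Wang, Global well-posedness of the one-dimensional cubic nonlinear Schrödinger equation in almost critical spaces, arXiv:1806.08761.

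[PV] F. Planchon, L. Vega, Bilinear virial identities and applications, *Ann. Sci. Éc. Norm. Supér.* 42 (2009).

[W] Cubic NLS on the circle with white-noise initial data: a strong solution, arXiv:2612.12903.

[Z] P. Zhidkov, On an infinite sequence of invariant measures for the cubic nonlinear Schrödinger equation, *Int. J. Math. Math. Sci.* 28 (2001).
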